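\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bp}{\boldsymbol\pi}
\newcommand{\eps}{\varepsilon}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

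\title{A uniform proof of the BMM symmetrising trace conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof that the generic Hecke algebra of every complex
reflection group has the canonical symmetrising trace predicted by Brou\'e,
Malle and Michel. This theorem was recently obtained by Chavli, Chlouveraki,
Pfeiffer and Psaromiligkos by means of the Shephard--Todd classification and
machine computation. Our proof uses neither. By shortening paths in the
hyperplane complement, we show that the straight segments from a point to a
generic orbit yield a basis of the Hecke algebra, which also reproves the
freeness conjecture of Brou\'e, Malle and Rouquier. The trace is then read off
from the coefficient of the longest segment.
\end{abstract}

\maketitle

\section{Introduction}

The generic Hecke algebra $\cH(W)$ of a complex reflection group $W$ is defined
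as a quotient of the group algebra of a braid group, and its two most basic
properties began as conjectures. The freeness conjecture of Brou\'e, Malle and
Rouquier \cite{BMR} predicts that $\cH(W)$ has a basis with $|W|$ elements over
its ring of parameters $R(W)$. The symmetrising trace conjecture of Brou\'e,
Malle and Michel \cite{BMM} predicts that the usual trace on the group algebra
of $W$ deforms to a symmetrising trace on $\cH(W)$ that is compatible with the
inversion of braids. The purpose of this paper is to prove the second
statement, and the first along the way, by one argument valid for every $W$.

When $W$ is a finite Coxeter group, both statements come from the length
function. Reduced words provide a basis $(T_w)_{w\in W}$, and the trace $\tau$
is the coefficient of $T_1$. The same trace can be seen at the other end of the
basis: if $w_0$ is the longest element, then $\tau(h)$ is the coefficient of
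$T_{w_0}^{-1}$ in the expansion of $hT_{w_0}^{-1}$ in the basis
$(T_w^{-1})_{w\in W}$. It is this second description that we generalise.

For the other groups, the existing proofs go through the Shephard--Todd
classification. Freeness was established in a long series of papers, including
\cite{MaPf} and ending with \cite{Tsu}; see \cite{Et} and \cite[\S2.2]{CCPP}
for the history. For the infinite series $G(de,e,n)$, the trace was constructed
in \cite{BreMa, MM98}, and its compatibility with inversion was known, apart
from one family of rank $2$, from \cite{BMM, GIM}. The groups
$G_4,\dots,G_{15}$, $G_{22}$ and $G_{24}$ were settled in
\cite{MM10, BCCK, BCC, ChPf}. Finally, Chavli, Chlouveraki, Pfeiffer and
Psaromiligkos dealt with all remaining cases
\cite[Theorems~1.1 and~1.2]{CCPP}. For each non-real exceptional group, they
search for a suitable basis and verify the required identities by computer. We
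give a new proof of their theorem.

\begin{theorem}\label{thm:main}
Every complex reflection group satisfies the BMM symmetrising trace conjecture
(Conjecture~\ref{conj:bmm}).
\end{theorem}

The idea is to replace the length of a word by the Euclidean length of a path.
A braid is represented by a path in the complement $\cM$ of the reflecting
hyperplanes, from a basepoint $x_0$ to a point of its orbit. The Hecke
relations allow us to pull such a path tight across the hyperplanes, at the
cost of replacing it by a linear combination of paths. This leads to the
following family of bases.

\begin{theorem}\label{thm:basis}
Let $y$ be a point outside a certain finite union of real hyperplanes. The
broken lines from $x_0$ through $wy$ to $wx_0$, for $w\in W$, represent an
$R(W)$-basis of $\cH(W)$.
\end{theorem}

To obtain the trace, consider the paths from $x_0$ to the orbit of $-x_0$.
Modulo the Hecke relations, those of length less than $2|x_0|$ span a direct
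summand of corank one. Composing with the half-turn from $-x_0$ to $x_0$ carries
this summand into $\cH(W)$, and we define $\tau$ to be the linear form that
vanishes on it and sends $1$ to $1$. This form is a trace because a strict
inequality between lengths survives a small move of $x_0$. It is non-degenerate
because two bases of segments pair triangularly. It is compatible with inversion
because a path and its reverse have the same length.

Section~\ref{sec:prel} fixes the notation and states the conjectures.
Theorem~\ref{thm:basis} is proved in Section~\ref{sec:bases}, and
Theorem~\ref{thm:main} in Section~\ref{sec:trace}. No previously known case of
either conjecture is used.

\subsection*{Related work}
The linear independence in Theorem~\ref{thm:basis} comes from the monodromy
argument of \cite[\S4]{BMR}, which we recall in Lemma~\ref{lem:indep}. Our
contribution is the spanning statement, with its control of lengths, and the
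construction of the trace. The closest classification-free result that we know
is Losev's theorem \cite{Lo} that each complex specialisation of $\cH(W)$ has a
largest finite-dimensional quotient, of dimension $|W|$.

Our shortening argument adapts the classical construction of geodesics from
minimising sequences, which goes back to Hilbert and Birkhoff. Allcock and Basak
\cite{AB} used geodesic segments to find generators of braid-like groups, and
Honda, Krutowski, Tian and Yuan \cite{HKTY1, HKTY2} related Hecke algebras to
Morse theory on path spaces and to Floer theory. The ordering of an orbit by a
real linear function in \S\ref{sec:nondeg} is modelled on Picard--Lefschetz
theory (compare \cite{Gr}). Two features of Section~\ref{sec:trace} have
computational counterparts in \cite[\S\S5.2, 6.3 and 6.5]{CCPP}, namely the
pairing of two different bases to obtain a triangular matrix, and the use of a
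square root of the full twist.

\section{Preliminaries}\label{sec:prel}

\subsection{Braids and Hecke algebras}\label{sec:hecke}
Let $V$ be a finite-dimensional complex vector space and let
$W\subset\mathrm{GL}(V)$ be a finite group generated by pseudo-reflections. We
do not assume that $W$ is irreducible, or that its fixed space $V^W$ is zero.
Fix a $W$-invariant Hermitian inner product on $V$, with norm $|\cdot|$. Let
$\cA$ be the set of reflecting hyperplanes and let
$\cM=V\setminus\bigcup_{H\in\cA}H$. For $H\in\cA$, choose a linear form
$\alpha_H$ with kernel $H$. The pointwise stabiliser $W_H$ of $H$ is cyclic. We
write $e_H$ for its order and $s_H$ for its generator of determinant
$\exp(2\pi i/e_H)$.

Steinberg's theorem \cite[Theorem~1.5]{St} says that the stabiliser $W_p$ of a
point $p\in V$ is generated by the groups $W_H$ with $p\in H$. So $W_p$ is a
reflection group whose hyperplanes are the elements of $\cA$ through $p$, and
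$W$ acts freely on $\cM$.

By a \emph{path} we mean a rectifiable path in $\cM$, and $\ell(\gamma)$ denotes
the length of $\gamma$. The straight segment from $x$ to $y$ is written $[x,y]$.
For $x,y\in\cM$, let $B(x,y)$ be the set of homotopy classes of paths in $\cM/W$
from the image of $x$ to the image of $y$. Such a class is represented by a path
$\gamma$ from a point of $Wx$ to a point of $Wy$, and equally by any translate
$w\gamma$. We use the same symbol for a path and its class. The product
$\gamma\gamma'$ is $\gamma$ followed by \emph{the translate of $\gamma'$ that
starts where $\gamma$ ends}. Its length is $\ell(\gamma)+\ell(\gamma')$.
(Composing in the other order gives the opposite algebra, which does not affect
the conjectures.)

Fix $x_0\in\cM$. The \emph{braid group} is $B(W)=B(x_0,x_0)$. Sending a path
from $x_0$ to $wx_0$ to the element $w$ defines a surjective homomorphism
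$B(W)\to W$. The \emph{full twist} $\bp\in B(W)$ is the class of
$t\mapsto\exp(2\pi it)x_0$, $0\le t\le1$.

Let $q\in H$, and let $v\ne0$ be orthogonal to $H$ and such that the disc
$\{q+\zeta v: |\zeta|\le1\}$ meets no other element of $\cA$. We call the path
\[
\sigma(t)=q+\exp(2\pi it/e_H)\,v,\qquad 0\le t\le1,
\]
a \emph{meridian} of $H$. Its image in $\cM/W$ is a loop, and the elements
$\gamma\sigma\gamma^{-1}$ of $B(W)$ are the \emph{braided reflections}
associated with $H$.

Take indeterminates $a_{H,j}$, for $H\in\cA$ and $0\le j<e_H$, subject to
$a_{wH,j}=a_{H,j}$, and put
\[
R=R(W)=\bZ\bigl[a_{H,0}^{\pm1},a_{H,1},\dots,a_{H,e_H-1}\bigr]_{H\in\cA},
\qquad f_H(T)=T^{e_H}-\sum_{j=0}^{e_H-1}a_{H,j}T^j .
\]

\begin{definition}
The \emph{generic Hecke algebra} $\cH(W)$ is obtained from $R[B(W)]$ by imposing
$f_H(\bs)=0$ for every $H\in\cA$ and every braided reflection $\bs$ associated
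with $H$.
\end{definition}

In \cite{BMR, BMM} the parameters are the roots of the $f_H$. Our results pass
to that setting by extension of scalars.

We shall need to move the two ends of a path independently. Let $\cH(x,y)$ be
the quotient of the free $R$-module on $B(x,y)$ by the span of all the elements
$\gamma f_H(\sigma)\gamma'$ in it, where $H\in\cA$, $\sigma$ is a meridian of
$H$, and $\gamma,\gamma'$ are paths. The product of paths induces associative
products $\cH(x,y)\times\cH(y,z)\to\cH(x,z)$, and multiplication by a path is an
isomorphism of $R$-modules. Since
$\gamma f_H(\sigma)\gamma'=f_H(\gamma\sigma\gamma^{-1})\gamma\gamma'$, we have
$\cH(x_0,x_0)=\cH(W)$.

\subsection{The conjectures}
The following statement is from \cite[\S4]{BMR}.

\begin{conjecture}[BMR freeness conjecture]\label{conj:bmr}
As an $R$-module, $\cH(W)$ is free of rank $|W|$.
\end{conjecture}

A linear form $\tau\colon\cH(W)\to R$ is a \emph{trace function} if
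$\tau(hh')=\tau(h'h)$ for all $h,h'$. It is a \emph{symmetrising trace} if
moreover the matrix of $(h,h')\mapsto\tau(hh')$ with respect to some pair of
bases, and hence every pair, is invertible over $R$. Let $\vee$ be the
involution of $R$ that corresponds to inverting the roots of the $f_H$, that is,
\[
a_{H,0}^\vee=a_{H,0}^{-1},\qquad
a_{H,j}^\vee=-a_{H,0}^{-1}\,a_{H,e_H-j}\quad(0<j<e_H).
\]
We can now state the conjecture of \cite[\S2.1]{BMM}, in the form given in
\cite[\S2.2]{CCPP}.

\begin{conjecture}[BMM symmetrising trace conjecture]\label{conj:bmm}
There is an $R$-linear form $\tau\colon\cH(W)\to R$ with the following
properties.
\begin{enumerate}
\item It is a symmetrising trace.
\item Under the specialisation $a_{H,0}\mapsto1$, $a_{H,j}\mapsto0$ for $j>0$,
it becomes the form $w\mapsto\delta_{1w}$ on $\bZ[W]$.
\item For every $\bb\in B(W)$, we have
$\tau(\bb^{-1})^\vee=\tau(\bb\bp)/\tau(\bp)$.
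\end{enumerate}
\end{conjecture}

A \emph{section basis} is a basis $(\bw)_{w\in W}$ of $\cH(W)$ such that each
$\bw$ is an element of $B(W)$ lifting $w$, with $\mathbf 1=1$. The
specialisation in Condition~(2) takes such a basis to the basis $W$ of $\bZ[W]$.
Hence that condition holds as soon as $\tau(\bw)=\delta_{1w}$ for some section
basis.

\section{Segment bases for complex reflection groups}\label{sec:bases}

In this section we prove Theorem~\ref{thm:basis}, together with a bound on the
lengths of the segments needed to express a given path.

\begin{definition}
A pair $(x,y)$ of points of $\cM$ is \emph{generic} if
$\alpha_H(wy)/\alpha_H(x)\notin\bR$ for all $H\in\cA$ and $w\in W$. For any
$x,y\in\cM$, a path $\gamma$ from $Wx$ to $Wy$ is \emph{short} if
$\ell(\gamma)<|x|+|y|$.
\end{definition}

Genericity means that $\lambda x+\mu wy\in\cM$ for all $w\in W$ and all real
$(\lambda,\mu)\ne(0,0)$. In particular, the segments $[x,wy]$ lie in $\cM$. The
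condition is symmetric in $x$ and $y$, and it is preserved when either point is
multiplied by an element of $W$ or by a non-zero real number. For fixed $x$, it
excludes exactly the points $y$ of finitely many real linear hyperplanes.

In \S\ref{sec:short} and \S\ref{sec:span}, we allow $R$ to be any commutative
ring and the $a_{H,j}=a_{wH,j}$ to be any elements of $R$ with $a_{H,0}$
invertible. When we pass from $W$ to a stabiliser $W_p$, we keep the same $R$
and the same polynomials $f_H$. We say that $(V,W)$ has the \emph{spanning
property} if, for every generic pair $(x,y)$, the segments $[x,wy]$, $w\in W$,
span $\cH(x,y)$.

\subsection{Shortening paths}\label{sec:short}
We first observe that, near a point $p$, we may compute with $W_p$ in place of
$W$.

\begin{lemma}\label{lem:local}
Let $U$ be an open ball centred at $p\in V$ that meets only those elements of
$\cA$ which contain $p$. Assume that $(V,W_p)$ has the spanning property. If
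$(x,y)$ is a generic pair of points of $U$, then every path $\gamma$ in
$U\cap\cM$ from $x$ to $y$ is, in $\cH(x,y)$, a linear combination of the
segments $[x,wy]$ with $w\in W_p$.
\end{lemma}

\begin{proof}
The pair $(x,y)$ is also generic for $W_p$. So an identity
$\gamma=\sum_{w\in W_p}r_w[x,wy]$, with $r_w\in R$, holds in the module attached
to $W_p$. It is a consequence of finitely many homotopies and of the Hecke
relations for finitely many meridians. A homothety $\psi$ with centre $p$ and
small positive ratio moves all the paths and homotopies involved, and the discs
of these meridians, into $U$. It commutes with $W_p$ and preserves the
hyperplanes through $p$. Inside $U$, the groups $W$ and $W_p$ have the same
hyperplanes and the same meridians. Therefore
$\psi(\gamma)=\sum r_w\,\psi([x,wy])$ holds in the module $\cH(\psi x,\psi y)$
attached to $W$.

Finally, any path $\eta$ in $U\cap\cM$ from $x$ to $W_py$ is homotopic, through
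homotheties, to $[x,\psi x]\,\psi(\eta)\,[\psi y,y]$. This applies to $\gamma$
and to the segments $[x,wy]$, $w\in W_p$, and gives the result.
\end{proof}

The next proposition is the key step of the paper. Its assumption on the
stabilisers will be removed by Proposition~\ref{prop:span}.

\begin{proposition}\label{prop:short}
Assume that $(V,W_p)$ has the spanning property for every $p\ne0$. Let $(x,y)$
be generic and let $\gamma$ be a short path from $x$ to $Wy$. Then $\gamma$ is,
in $\cH(x,y)$, a linear combination of the segments $[x,wy]$ with
$|x-wy|\le\ell(\gamma)$.
\end{proposition}

\begin{proof}
Let $E$ be the span of these segments, and suppose that $\gamma\notin E$. Let
$L\le\ell(\gamma)$ be the infimum of the lengths of the paths from $x$ to $Wy$
that do not belong to $E$. Choose such paths $\gamma_k\colon[0,1]\to\cM$, of
constant speed, with $\ell(\gamma_k)\to L$. By the Arzel\`a--Ascoli theorem and
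the finiteness of $Wy$, we may assume that they all have the same endpoint and
converge uniformly to an $L$-Lipschitz map $c\colon[0,1]\to V$. The map $c$
might meet some hyperplanes, but it avoids the origin, because $L<|x|+|y|$.

\smallskip
\emph{Step 1: near each $t\in(0,1)$, the map $c$ agrees modulo $W$ with an
affine map.} Let $p=c(t)$ and let $U$ be a ball as in Lemma~\ref{lem:local}.
Choose $\eps>0$ such that $I=[t-\eps,t+\eps]$ lies in $[0,1]$ and
$c(I)\subset U$. Then $\gamma_k(I)\subset U$ for large $k$. Put
$x_k=\gamma_k(t-\eps)$. Choose $y_k\in U$ such that $(x_k,y_k)$ is generic and
the segment $\eta_k=[\gamma_k(t+\eps),y_k]$ lies in $\cM$ and has length less
than $1/k$. Lemma~\ref{lem:local}, applied to $\gamma_k|_I\,\eta_k$, expresses
$\gamma_k$ as a linear combination of the paths
\[
\gamma_k|_{[0,t-\eps]}\;[x_k,wy_k]\;\eta_k^{-1}\;\gamma_k|_{[t+\eps,1]},
\qquad w\in W_p .
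\]
At least one of them is not in $E$, and so has length at least $L$. Some
$w\in W_p$ has this property for infinitely many $k$. Passing to the limit, we
obtain
\[
(1-2\eps)L+|c(t-\eps)-wc(t+\eps)|\ge L .
\]
Since $w$ fixes $p$, the map $I\to V$ equal to $c$ on $[t-\eps,t]$ and to $wc$
on $[t,t+\eps]$ is well defined and $L$-Lipschitz. We have just seen that its
endpoints are at least $2\eps L$ apart. By the equality case of the triangle
inequality, it is affine.

\smallskip
\emph{Step 2: $c$ is one of the segments $[x,wy]$.} Let $g\colon[0,1]\to V$ be
an affine map that agrees with $c$ modulo $W$ on some open interval. If
$\varphi$ is a $W$-invariant polynomial on $V$, then $\varphi\circ c$ is locally
polynomial on $(0,1)$ by Step~1, so it equals $\varphi\circ g$ on all of
$[0,1]$. The invariant polynomials of a finite group separate its orbits, hence
$g(t)\in Wc(t)$ for all $t$. Replacing $g$ by a translate, we may assume that
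$g(0)=x$, and then $g=[x,wy]$ for some $w\in W$. As $(x,y)$ is generic, $g$ lies
in $\cM$. Therefore $c$ lies in $\cM$ too, and $c=g$ by the uniqueness of lifts
along the covering $\cM\to\cM/W$.

\smallskip
Now $\ell(c)\le L\le\ell(\gamma)$, so $c\in E$. But $\cM$ is open, so $\gamma_k$
is homotopic to $c$ in $\cM$ for large $k$. This contradicts $\gamma_k\notin E$.
\end{proof}

\subsection{The spanning property}\label{sec:span}
We now use Proposition~\ref{prop:short} to pass from the stabilisers to $W$
itself.

\begin{proposition}\label{prop:span}
Every complex reflection group $(V,W)$ has the spanning property.
\end{proposition}

\begin{proof}
We use induction on $\dim V$. There is nothing to prove if $V=0$.

\smallskip
\emph{Case 1: $V^W\ne0$.} Let $V'$ be the orthogonal complement of $V^W$. Then
$\cM=(\cM\cap V')\times V^W$. The projection to the first factor is an
equivariant homotopy equivalence. It maps the meridians onto the meridians,
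generic pairs to generic pairs, and segments to segments. So the spanning
property of $(V',W)$ implies that of $(V,W)$.

\smallskip
\emph{Case 2: $V^W=0$ and $\dim V=1$.} Here $\cM=\bC^\times$, and $W$ is cyclic
of order $e=e_H$, where $H=\{0\}$. Let $(x,y)$ be generic. An element of
$B(x,y)$ is determined by the total change $\theta$ of the argument along it,
and $\theta$ runs over a coset of $(2\pi/e)\bZ$ that does not contain $\pm\pi$.
The segments are the $e$ classes with $|\theta|<\pi$. They are thus of the form
$\gamma,\gamma\sigma,\dots,\gamma\sigma^{e-1}$, where $\sigma$ is the meridian
starting at $y$, while $B(x,y)=\{\gamma\sigma^j: j\in\bZ\}$. Since
$f_H(\sigma)=0$ and $a_{H,0}$ is invertible, they span $\cH(x,y)$.

\smallskip
\emph{Case 3: $V^W=0$ and $\dim V\ge2$.} For $p\ne0$, the pair $(V,W_p)$ falls
under Case~1, so Proposition~\ref{prop:short} applies to $W$. Fix $x\in\cM$.
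Whenever $(x,y)$ is generic, write $E(y)\subseteq\cH(x,y)$ for the span of the
segments $[x,wy]$. It depends only on the orbit of $y$.

Let $\Omega$ be the complement in $\cM$ of the real lines $\bR\,wx$, $w\in W$.
Every $q\in\Omega$ satisfies $|x-wq|<|x|+|q|$ for all $w$. By continuity, $q$ is
the centre of an open ball $D\subset\Omega$ such that
\[
|x-wy'|+|y'-y''|<|x|+|y''|\qquad\text{for all }y',y''\in D\text{ and }w\in W .
\]
In other words, the paths $[x,wy']\,[y',y'']$ are short. If $(x,y')$ and
$(x,y'')$ are generic, then Proposition~\ref{prop:short} gives
\begin{equation}\label{eq:move}
E(y')\,[y',y'']\subseteq E(y'').
\end{equation}

Now let $(x,y)$ be generic, so that $Wy\subset\Omega$, and let $\beta\in B(y,y)$.
The lines that we removed have real codimension at least $3$, so $\beta$ is
represented by a path in $\Omega$. It is therefore represented by a polygonal
path each of whose edges lies in one of the balls $D$. After a small
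perturbation of the interior vertices, every vertex forms a generic pair with
$x$. Applying \eqref{eq:move} to each edge in turn, we obtain
$E(y)\beta\subseteq E(y)$. Since every element of $B(x,y)$ has the form
$[x,y]\beta$, we conclude that $E(y)=\cH(x,y)$.
\end{proof}

\subsection{Linear independence}
From now on $R=R(W)$ again. The following lemma is due to Brou\'e, Malle and
Rouquier \cite[\S4, proof of Theorem~4.24]{BMR}. We include their argument,
which is independent of the classification.

\begin{lemma}\label{lem:indep}
For each $w\in W$, let $\bw\in B(W)$ be a lift of $w$. Then the elements $\bw$
are $R$-linearly independent in $\cH(W)$.
\end{lemma}

\begin{proof}
Choose small elements $A_H\in\bC[W_H]$ with $wA_Hw^{-1}=A_{wH}$, and consider
the equation
\[
dF=F\sum_{H\in\cA}A_H\,\frac{d\alpha_H}{\alpha_H}
\]
for a $\bC[W]$-valued function $F$ on $\cM$. By Kohno's criterion (see
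\cite[\S4]{BMR}), such an equation is integrable if, for each subspace $X$ of
codimension $2$, the sum $\sum_{H\supset X}A_H$ commutes with each of its terms.
This holds here, because the sum is invariant under conjugation by $W_H$ for all
$H\supset X$. For a path $\gamma$, let $F_\gamma$ be the final value of the
solution along $\gamma$ with initial value $1$. Then
$F_{w\gamma}=wF_\gamma w^{-1}$. So the formula $\rho(\gamma)=F_\gamma w$, for
$\gamma$ from $x_0$ to $wx_0$, defines a homomorphism
$\rho\colon B(W)\to\bC[W]^\times$.

On the disc of a meridian $\sigma$ of $H$, with coordinate $\zeta$, the equation
has a simple pole at $0$ with residue $A_H$. As $A_H$ is small, it has a unique
solution of the form $\zeta^{A_H}G(\zeta)$ with $G$ holomorphic and $G(0)=1$.
Uniqueness gives $G(\exp(2\pi i/e_H)\zeta)=s_HG(\zeta)s_H^{-1}$. Therefore
\[
F_\sigma s_H=G(1)^{-1}\,t_H\,G(1),\qquad\text{where }
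t_H=\exp(2\pi iA_H/e_H)\,s_H ,
\]
and $\rho$ sends the braided reflections associated with $H$ to conjugates of
$t_H$. Thus $\rho$ extends to a ring homomorphism $\cH(W)\to\bC[W]$, once we
specialise each $f_H$ to the characteristic polynomial of $t_H$ acting on
$\bC[W_H]$.

The elements $\rho(\bw)$ depend continuously on the $A_H$, and $\rho(\bw)=w$
when all $A_H$ vanish. So they are linearly independent for $(A_H)$ in a
neighbourhood of $0$. The corresponding values of the $a_{H,j}$ fill a
neighbourhood of the point where $f_H=T^{e_H}-1$ for all $H$. The coefficients
of any relation $\sum r_w\bw=0$ vanish on this neighbourhood, so they are zero.
\end{proof}

\begin{theorem}\label{thm:seg}
If $(x,y)$ is generic, then the segments $[x,wy]$, $w\in W$, form an $R$-basis
of $\cH(x,y)$. In particular, Theorem~\ref{thm:basis} and
Conjecture~\ref{conj:bmr} hold.
\end{theorem}

\begin{proof}
Take $x$ as the basepoint. The braids $[x,wy]\,[y,x]$ span $\cH(W)$ by
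Proposition~\ref{prop:span}. They lift the elements $w$ of $W$, so they are
linearly independent by Lemma~\ref{lem:indep}. It remains to multiply them on
the right by $[x,y]$.
\end{proof}

\section{Short paths and the BMM conjecture}\label{sec:trace}

In this section we construct $\tau$ and verify the three conditions of
Conjecture~\ref{conj:bmm}. We may assume that $W\ne\{1\}$, so that $0\notin\cM$.
For $x\in\cM$, let $\Delta_x\in B(x,-x)$ be the \emph{half-turn}
$t\mapsto\exp(\pi it)x$, $0\le t\le1$. Thus $\bp=\Delta_{x_0}\Delta_{-x_0}$. For
a path $\gamma$, let $\tilde\gamma$ be the antipodal path $t\mapsto-\gamma(t)$,
which has the same length. The homotopy $(s,t)\mapsto\exp(\pi it)\gamma(s)$
shows that
\begin{equation}\label{eq:nat}
\gamma\,\Delta_y=\Delta_x\,\tilde\gamma\qquad\text{for all }\gamma\in B(x,y).
\end{equation}

\subsection{Construction of the linear form}
For $x\in\cM$, let $N(x)\subseteq\cH(x,-x)$ be the span of the short paths, that
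is, of the paths of length less than $2|x|$. The ring $R$ is noetherian, and
$\cH(x,-x)\cong\cH(W)$ is finitely generated by Theorem~\ref{thm:seg}. Hence
$N(x)$ is spanned by \emph{finitely many} short paths.

\begin{lemma}\label{lem:corank}
Let $(x,z)$ be generic. Then $\cH(x,-x)$ has a basis $(\bc_w)_{w\in W}$, where
$\bc_w$ is a path from $x$ to $-wx$, such that $\bc_1=[x,z]\,[z,-x]$ and the
$\bc_w$ with $w\ne1$ form a basis of $N(x)$.
\end{lemma}

\begin{proof}
Put $y=-x+\eps z$. None of the real hyperplanes excluded by genericity contains
$z$, so $(x,y)$ is generic for all small $\eps>0$. By Theorem~\ref{thm:seg}, the
paths
\[
\bc_w=[x,wy]\,[y,-x],\qquad w\in W,
\]
form a basis of $\cH(x,-x)$. The paths $\bc_1$ and $[x,z]\,[z,-x]$ are
homotopic, since both lie in $(\bR x+\bR_{\ge0}z)\setminus\{0\}$, which is a
contractible subset of $\cM$.

If $w\ne1$, then $wx\ne x$, so $\ell(\bc_w)$ tends to $|x+wx|<2|x|$ as
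$\eps\to0$. Hence $\bc_w\in N(x)$ for small $\eps$. Conversely, let
$\gamma_1,\dots,\gamma_m$ be short paths that span $N(x)$. Since $|x-y|$ tends
to $2|x|$, for small $\eps$ all the paths $\gamma_j\,[-x,y]$ have length less
than $|x-y|$, and in particular they are short. By
Proposition~\ref{prop:short}, they are linear combinations of the segments
$[x,wy]$ with $w\ne1$. So each $\gamma_j$ is a linear combination of the $\bc_w$
with $w\ne1$.
\end{proof}

We apply the lemma with $z$ close to $-ix$, the midpoint of $\Delta_{-x}$. Then
$\bc_1=\Delta_{-x}^{-1}$, and multiplying on the right by $\Delta_{-x}$ we
obtain
\begin{equation}\label{eq:dec}
\cH(x,x)=R\cdot1\;\oplus\;N(x)\,\Delta_{-x},
\end{equation}
where the first summand is free of rank one.

\begin{definition}\label{def:tau}
Let $\tau_x\colon\cH(x,x)\to R$ be the linear form with $\tau_x(1)=1$ and kernel
$N(x)\Delta_{-x}$. We put $\tau=\tau_{x_0}\colon\cH(W)\to R$.
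\end{definition}

The form $\tau_x$ depends only on the orbit of $x$. For $x=x_0$ and $z$ as
above, the braids $\bw=\bc_w\Delta_{-x}$ form a section basis of $\cH(W)$, and
\begin{equation}\label{eq:lift}
\tau(\bw)=\delta_{1w}\qquad\text{for all }w\in W.
\end{equation}

\begin{example}
Let $V=\bC$ and let $W$ be cyclic of order $e$, with braided reflection $\bs$.
The argument changes by $-\pi$ along $\bc_1$, and by $-\pi+2\pi j/e$, with
$0<j<e$, along the other paths $\bc_w$. The half-turn adds $\pi$ to these
angles. So our section basis is $1,\bs,\dots,\bs^{e-1}$, and $\tau$ is the
coefficient of $1$ in this basis.
\end{example}

\subsection{The trace property}
We show that the forms $\tau_x$ are compatible with every change of basepoint.

\begin{proposition}\label{prop:trace}
For all $x,y\in\cM$ and $\gamma\in B(x,y)$, we have
\begin{equation}\label{eq:conj}
\tau_y(\gamma^{-1}h\gamma)=\tau_x(h)\qquad\text{for all }h\in\cH(x,x).
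\end{equation}
In particular, $\tau$ is a trace function.
\end{proposition}

\begin{proof}
Fix $x$, and let $\gamma_1,\dots,\gamma_m$ be short paths that span $N(x)$.
There is an open ball $D_x\subset\cM$ centred at $x$ such that
$\ell(\gamma_j)+2|x-y|<2|y|$ for all $j$ and all $y\in D_x$. Let $\gamma=[x,y]$
with $y\in D_x$. By \eqref{eq:nat}, applied to $\tilde\gamma$,
\[
\gamma^{-1}(\gamma_j\Delta_{-x})\gamma
=(\gamma^{-1}\gamma_j\tilde\gamma)\,\Delta_{-y},
\]
and the path $\gamma^{-1}\gamma_j\tilde\gamma$ is short by the choice of $D_x$.
So conjugation by $\gamma$ maps $\ker\tau_x$ into $\ker\tau_y$. It also maps $1$
to $1$, hence \eqref{eq:conj} holds for this $\gamma$, by \eqref{eq:dec}.

The set of classes $\gamma$ satisfying \eqref{eq:conj} is closed under products
and inverses. It contains every path lying in a ball $D_x$, since such a path is
homotopic to $[x,y]^{-1}[x,y']$ for some $y,y'\in D_x$. By compactness, it
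contains every path. Taking $x=y=x_0$ gives $\tau(h\bb)=\tau(\bb h)$ for all
$h\in\cH(W)$ and $\bb\in B(W)$, and the braids span $\cH(W)$.
\end{proof}

\subsection{Non-degeneracy}\label{sec:nondeg}
We pair the segments from $x_0$ to an orbit near the origin with the segments
from that orbit to $-x_0$.

\begin{proposition}\label{prop:nondeg}
There are two bases of $\cH(W)$ with respect to which the matrix of
$(h,h')\mapsto\tau(hh')$ is triangular, with units of $R$ on the diagonal.
\end{proposition}

\begin{proof}
Write $x=x_0$. The points $w^{-1}x$, $w\in W$, are distinct. We can therefore
choose $z_0$ such that $(x,z_0)$ is generic and the real numbers
$m(w)=\operatorname{Re}\langle x,wz_0\rangle/|x|$ are pairwise distinct. Let
$z=\eps z_0$, with $\eps>0$. By Theorem~\ref{thm:seg}, the segments
\[
\mathbf p_u=[x,uz]\quad(u\in W)\qquad\text{and}\qquad
\mathbf q_v=[vz,-x]\quad(v\in W)
\]
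form bases of $\cH(x,z)$ and $\cH(z,-x)$ respectively. Hence
$(\mathbf p_u\mathbf p_1^{-1})_{u\in W}$ and
$(\mathbf p_1\mathbf q_v\Delta_{-x})_{v\in W}$ are bases of $\cH(W)$, and the
corresponding matrix has entries $\tau(\mathbf p_u\mathbf q_v\Delta_{-x})$.

As $\eps\to0$, we have
\[
\ell(\mathbf p_u\mathbf q_v)=|x-\eps uz_0|+|x+\eps vz_0|
=2|x|+\eps\bigl(m(v)-m(u)\bigr)+O(\eps^2).
\]
So, for small $\eps$, the path $\mathbf p_u\mathbf q_v$ is short whenever
$m(v)<m(u)$, and the corresponding entry is zero. The matrix is thus triangular
when $W$ is ordered by $m$.

By Lemma~\ref{lem:corank}, applied to the generic pair $(x,uz)$, the path
$\mathbf p_u\mathbf q_u=[x,uz]\,[uz,-x]$ generates the module $\cH(x,-x)/N(x)$.
The map $h\mapsto\tau(h\Delta_{-x})$ is an isomorphism from this module onto
$R$. Therefore the diagonal entries are units.
\end{proof}

\subsection{Condition~(3)}
The map $\sum r_\bb\bb\mapsto\sum r_\bb^\vee\bb^{-1}$ is a $\vee$-semilinear
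anti-automorphism of $R[B(W)]$. It sends $f_H(\bs)$ to
$-a_{H,0}^{-1}\bs^{-e_H}f_H(\bs)$, so it induces a $\vee$-semilinear map
$\iota\colon\cH(W)\to\cH(W)$, as in \cite[Proposition~1.26]{BMM}.

\begin{proposition}\label{prop:inv}
The element $\tau(\bp)$ is a unit of $R$, and
$\tau(\bp\,\iota(h))=\tau(h)^\vee\,\tau(\bp)$ for all $h\in\cH(W)$.
\end{proposition}

\begin{proof}
Write $x=x_0$. Both sides of the identity are $\vee$-semilinear in $h$, and they
agree for $h=1$. By \eqref{eq:dec}, it remains to consider
$h=\gamma\Delta_{-x}$, where $\gamma$ is a short path from $Wx$ to $-Wx$. The
right-hand side is then zero. The path $\tilde\gamma^{-1}$ also goes from $Wx$
to $-Wx$ and is short, and \eqref{eq:nat} gives
\[
\bp\,\iota(h)=\Delta_x\Delta_{-x}\,\Delta_{-x}^{-1}\gamma^{-1}
=\Delta_x\gamma^{-1}=\tilde\gamma^{-1}\Delta_{-x}\in N(x)\Delta_{-x}.
\]
So the left-hand side is zero as well. Finally, the identity for $h=\bp$ reads
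$1=\tau(\bp)^\vee\tau(\bp)$.
\end{proof}

\subsection{Conclusion}
The following statement is the precise form of Theorem~\ref{thm:main}.

\begin{theorem}
For every complex reflection group $W$, the linear form $\tau$ of
Definition~\ref{def:tau} satisfies the three conditions of
Conjecture~\ref{conj:bmm}. Moreover, it is the coefficient of $1$ in a section
basis of $\cH(W)$.
\end{theorem}

\begin{proof}
Propositions~\ref{prop:trace} and~\ref{prop:nondeg} give Condition~(1). The last
assertion is \eqref{eq:lift}, and it implies Condition~(2). Condition~(3) is
Proposition~\ref{prop:inv} for $h=\bb^{-1}$, since $\tau(\bp\bb)=\tau(\bb\bp)$.
\end{proof}

\end{document}
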